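\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{review}[theorem]{Review}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\op}{\operatorname}
\newcommand{\Emb}{\op{SympEmb}}
\newcommand{\GW}{\op{GW}}

\title{Essential products of spheres in spaces of symplectic embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a generic pair of ellipsoids of dimension at least six, we show that the space of symplectic embeddings of the first into the second is either empty or contains homologically essential products of arbitrarily many odd-dimensional spheres. Its rational homology is then infinite-dimensional, and its homotopy type jumps at a dense set of parameters. For embeddings of an ellipsoid into a polydisk we find essential tori of every dimension, and hence infinitely generated fundamental groups. The families are built by changing the symplectic form near isotropic spheres, and are detected by parametrized Gromov--Witten invariants.
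\end{abstract}

\section{Introduction}

Once one domain is known to embed symplectically into another, we can ask in how many ways it does so. The answer is a topological space, and its homotopy type is rarely known, even for the simplest domains.

Write $\mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2)$ for $z\in\C^n$. For $a\in(0,\infty)^n$, the \emph{ellipsoid} and the \emph{polydisk} are
\[
E(a)=\Big\{\sum_i \mu_i/a_i\le 1\Big\},\qquad P(a)=\{\mu_i\le a_i\text{ for all }i\},
\]
and $B^{2n}(c)=E(c,\dots,c)$ is the ball. We write $\Emb(U,V)$ for the space of symplectic embeddings of $U$ into the interior of $V$, with the $C^\infty$ topology. The question of when these spaces are nonempty goes back to Gromov \cite{Gr85} and is surveyed in \cite{Sc}. Most of what is known about their topology concerns dimension four.

\begin{theorem}[\cite{McD}]
If $n=2$, every nonempty space $\Emb(E(a),E(b))$ is connected.
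\end{theorem}

Cristofaro-Gardiner \cite{CG} extended this to embeddings of concave into convex toric domains, and Munteanu \cite{Mu} found noncontractible loops of embeddings between toric domains. Entire homotopy types have been computed for balls in rational surfaces \cite{LP,Pi,ALP,AKP1}; see also \cite{ALLP,AKP2}. In these computations the homotopy type is constant on open chambers of capacities. For example, the space of unparametrized balls of any given capacity in $\mathbb{CP}^2$, when nonempty, is homotopy equivalent to $\mathbb{CP}^2$ \cite{Pi}.

In higher dimensions, Hind \cite{Hi} found nonisotopic embeddings of polydisks. For ellipsoids we have the following theorem of Chaidez and Munteanu.

\begin{theorem}[\cite{CM}]\label{thm:CM}
If $a_1<b_1<a_2<b_2<\dots<a_n<b_n<2a_1$, then the coordinate rotations define a map $T^n\to\Emb(E(a),E(b))$ that is injective on homology with $\Z/2$ coefficients.
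\end{theorem}

This gives $2^n$ independent classes, all represented by linear embeddings. It leaves open how large the homology really is, and whether the homotopy type is constant on chambers such as the one in Theorem \ref{thm:CM}.

\subsection{Main result}

We show that in dimension at least six the homology is generically infinite-dimensional, and that there are no chambers.

Call a map \emph{essential} if it is injective on rational homology. For $a\in\Q^n_{>0}$, let $\op{per}(a)$ be the least positive number that is an integer multiple of every $a_i$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $n\ge3$, and let $\mathcal U\subset(0,\infty)^{2n}$ be the open set of pairs $(a,b)$ for which $\Emb(E(a),E(b))$ is nonempty.
\begin{itemize}
\item[(a)] For all $(a,b)$ in a dense $G_\delta$ subset of $\mathcal U$, and for every $N$, there is an essential map
\[
\Phi:S^{2k_1-1}\times\dots\times S^{2k_N-1}\to\Emb(E(a),E(b))\qquad\text{with all }k_i\ge N.
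\]
\item[(b)] The same holds for every rational pair $(a,b)\in\mathcal U$ with
\begin{equation}\label{eq:star}
\sum_i\frac1{a_i}-\sum_i\frac1{b_i}>\frac1{\op{per}(a)}+\frac1{\op{per}(b)},
\end{equation}
and these pairs are dense in $\mathcal U$. For such a pair, $\Phi$ can be chosen to pass through any given embedding, and to become null-homotopic after restriction to $E(ta)$ for every $t<1$.
\end{itemize}
\end{theorem}

In particular, these spaces have nonzero rational homology and homotopy groups in infinitely many degrees, and are not homotopy equivalent to finite-dimensional complexes. By (b), there is no open set of parameters on which all restriction maps are weak equivalences.

When the target is a polydisk, infinitely many independent classes can already occur in degree one.

\begin{theorem}\label{thm:tori}
Let $n\ge3$, and let $\mathcal V$ be the nonempty open set of pairs $(a,b)$ with
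\[
a_i<b_i\ \text{ for all }i,\qquad \frac{2}{\max_i b_i}<\sum_i\frac1{a_i}<\frac2{\min_i b_i}.
\]
For all $(a,b)$ in a dense $G_\delta$ subset of $\mathcal V$, the component of the inclusion in $\Emb(E(a),P(b))$ contains essential tori of every dimension. In particular, its fundamental group is not finitely generated. The same holds for $\Emb(E(1,2,2),P(\frac54,3,3))$.
\end{theorem}

For balls the degrees are explicit.

\begin{proposition}\label{prop:balls}
Let $n\ge3$ and let $0<c<\frac{n-1}{n+1}$ be rational. Consider the positive integers of the form
\[
k=(n-1)m-(n+1)d-(n-3),\qquad d,m\in\Z_{>0},\quad d/m=c.
\]
There are infinitely many of them. For any distinct $k_1,\dots,k_N$ among them, there is an essential map $\prod_iS^{2k_i-1}\to\Emb(B^{2n}(c),B^{2n}(1))$.
\end{proposition}

For instance, $\Emb(B^6(\frac13),B^6(1))$ contains an essential $S^3\times S^7\times\dots\times S^{4N-1}$ for every $N$.

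\begin{remark}[Comparison to \cite{CM}]
The parameters in Theorem \ref{thm:CM} form an open subset of $\mathcal U$. For generic such parameters, Theorem \ref{thm:main} shows that the rotation torus is not a deformation retract, and carries only a finite-dimensional part of an infinite-dimensional homology. Our proof does not use Theorem \ref{thm:CM}.
\end{remark}

\begin{remark}[Origins of the method]
The idea of detecting a sphere of symplectic forms by a curve of negative index in a bounding disk is due to Kronheimer \cite{Kr}, and was developed by Buse \cite{Bu}. Our local model is a higher rank, symplectic counterpart of the deformations of negative spheres that they use. The passage between families of embeddings and forms on blow-ups follows \cite{McD,LP}. What we add is the insertion of the model along an isotropic sphere, at an arbitrarily small scale and compatibly with the boundaries of both domains. This uses an $h$-principle that is unavailable in dimension four.
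\end{remark}

\begin{remark}[What is not proved]
We expect the homology to be infinite-dimensional for more parameters than those above, but the construction gives no effective bound on how far each family can be enlarged. This is why Theorem \ref{thm:main}(a) is only generic. We prove nothing about round balls with $c\ge\frac{n-1}{n+1}$, or about the number of components.
\end{remark}

\noindent\textbf{Organization.} In \S\ref{sec:setup} we attach closed symplectic manifolds to embeddings and state the two main results that we quote. In \S\ref{sec:proof} we construct the families, count curves, and prove the statements above. Three technical lemmas are deferred to \S\ref{sec:technical}.

\section{Geometric setup}\label{sec:setup}

Throughout, $n\ge3$. We write $\lambda_{\rm std}$ for the standard Liouville form on $\C^n$, and $\omega$ for its differential and for the forms it induces on cuts.

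\subsection{Cuts and walls}

\begin{notation}[Domains]
The source is $E=E(a)$ with $a$ rational. Put $\alpha=\op{per}(a)$ and $w=(\alpha/a_1,\dots,\alpha/a_n)$, a primitive integer vector. The function $H=\langle w,\mu\rangle$ generates an effective circle action, and $tE:=E(ta)=\{H\le t\alpha\}$. The target is
\[
V=\{\langle w^j,\mu\rangle\le\beta_j\text{ for }j=1,\dots,s\},
\]
where $\beta_j>0$ and the $w^j\in\Z^n_{\ge0}$ are primitive vectors whose supports partition $\{1,\dots,n\}$. This covers rational ellipsoids ($s=1$) and all polydisks ($s=n$). We write $|w|$ for the sum of the entries of $w$.

Put $\cE_t=\Emb(tE,V)$ and $\cE=\cE_1$. A \emph{smooth family} in $\cE_t$ will always come with a smooth symplectic extension to a neighborhood of $tE$, locally uniformly in the parameter. Lemma \ref{lem:smooth} shows that this loses nothing.
\end{notation}

\begin{review}[Cuts and resolutions]\label{rev:cut}
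Let $\varphi\in\cE_t$. Remove the interior of $\varphi(tE)$ from $V$, and perform symplectic cuts \cite{Le} along $\varphi(\partial(tE))$ and along the $s$ faces of $V$. The result is a closed symplectic orbifold $X(\varphi)$ with divisors $D_0,D_1,\dots,D_s$. The divisor $D_0$ comes from the source and is disjoint from the others. If $D$ denotes their union, then
\[
X(\varphi)\setminus D=\op{int}(V)\setminus\varphi(tE)\simeq S^{2n-1}.
\]
The singular locus is a nowhere dense closed subset of $D$.

Neighborhoods of $D_0$ and of $D_1\cup\dots\cup D_s$ are identified with open subsets of the toric orbifolds with moment polyhedra $\{\mu\ge0,\ \langle w,\mu\rangle\ge t\alpha\}$ and $\mu(V)$. We call these the \emph{toric charts}. Resolve the two toric orbifolds by star subdivisions of their singular cones \cite[\S2.6]{Fu}, realizing each subdivision by a small symplectic cut. Near $D_0$, scale the sizes of these cuts by $t$. Gluing in the result gives a closed symplectic manifold $\widehat X(\varphi)$. It agrees with $X(\varphi)$ outside a neighborhood of the singular locus, which can be made as small as we wish.

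For a compact smooth family, with $t$ possibly varying, any sufficiently small resolution can be used for all members at once. The manifolds $\widehat X(\varphi)$ then form a smooth fiber bundle. If $t$ is constant, the cohomology class of the fiberwise form is locally constant, so this is a symplectic fiber bundle.
\end{review}

\begin{definition}[Walls]\label{def:wall}
A \emph{wall} is a tuple of integers $A=(m;d_1,\dots,d_s)$ with $m\ge1$ and $d_j\ge0$, such that
\begin{equation}\label{eq:wall}
m\alpha=\sum_jd_j\beta_j\qquad\text{and}\qquad k(A):=m(|w|-1)-\sum_jd_j(|w^j|+1)-(n-3)\ge1.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:class}
Let $A$ be a wall and $\varphi\in\cE_t$. There is a unique class in $H_2(\widehat X(\varphi);\Z)$, also denoted $A$, whose intersection number is $m$ with $D_0$, is $d_j$ with $D_j$, and is $0$ with the exceptional divisors of the resolution. It satisfies
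\begin{equation}\label{eq:class}
\omega(A)=(1-t)m\alpha,\qquad c_1(A)=-k(A)-(n-3)<0.
\end{equation}
\end{lemma}

\begin{proof}
The complement of all these divisors is homotopy equivalent to $S^{2n-1}$, so its $H_2$ vanishes. This gives uniqueness. For existence, take $m$ small disks normal to $D_0$ and $d_j$ normal to $D_j$, at generic points. Join their boundaries by a planar surface in the simply connected complement.

As the disks shrink, their boundaries tend to free circle orbits, of actions $t\alpha$ and $\beta_j$ respectively. Stokes' theorem gives $\omega(A)=\sum_jd_j\beta_j-mt\alpha$.

The form $dz_1\wedge\dots\wedge dz_n$ on the target trivializes the canonical bundle off $D$. Along $\varphi(\partial(tE))$ it is homotopic to the corresponding trivialization on the source, since $H^1(S^{2n-1})=0$. In the toric charts, $dz_1\wedge\dots\wedge dz_n$ vanishes to order $|w|-1$ along $D_0$ and has a pole of order $|w^j|+1$ along $D_j$. Hence $c_1(A)=\sum_jd_j(|w^j|+1)-m(|w|-1)$.
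\end{proof}

\subsection{Curve counts and isotropic surfaces}

\begin{review}[Parametrized Gromov--Witten invariants]\label{rev:GW}
Let $\mathfrak X\to P$ be a symplectic fiber bundle with closed $2n$-dimensional fiber over a closed oriented manifold. Let $A$ be a locally constant family of fiberwise homology classes with
\[
\dim P+2(n-3)+2c_1(A)=0.
\]
Choose a fiberwise tame almost complex structure. The space of fiberwise stable maps of genus zero in class $A$ has a virtual count $\GW_A(\mathfrak X)\in\Q$, independent of this choice; see \cite{LO,Ru} and also \cite{BL}. We use three standard properties.
\begin{itemize}
\item[(GW1)] If the moduli space consists of finitely many embedded spheres, all parametrically regular, then $\GW_A$ is their signed count.
\item[(GW2)] $\GW_A$ is unchanged under deformations through symplectic fiber bundles. The symplectic class may change during the deformation.
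\item[(GW3)] $\GW_A=0$ if the symplectic fiber bundle and the class $A$ extend over a compact oriented manifold with boundary $P$.
\end{itemize}
\end{review}

\begin{review}[Isotropic surfaces]\label{rev:h}
Let $S$ be a compact connected oriented surface with boundary, and let $(M,\omega)$ be a symplectic manifold of dimension $2n\ge6$. Suppose that $f:S\to M$ is an isotropic embedding near $\partial S$, and that $\int_Sf^*\omega=0$. Then $f$ is homotopic, relative to a neighborhood of $\partial S$, to an isotropic embedding.

This is the relative form of Gromov's $h$-principle for subcritical isotropic embeddings \cite{Gr86}, \cite[\S12.4]{EM}. Its formal hypotheses hold automatically here. A generic map of a surface is an embedding, and the Stiefel manifolds of real $2$-frames in $\R^{2n}$ and of unitary $2$-frames in $\C^n$ are both $2$-connected.
\end{review}

\section{Proof of the main result}\label{sec:proof}

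The results of the introduction will follow from the next theorem, which we prove using the three lemmas of \S\ref{sec:technical}.

\begin{theorem}\label{thm:wall}
Let $\varphi^0\in\cE$, and let $A_1,\dots,A_N$ be distinct walls, with $k_i=k(A_i)$. Assume that for each $k=k_i$ the derivative at the origin induces a surjection
\begin{equation}\label{eq:H}
H_{2k}(\cE;\Q)\to H_{2k}(\op{Sp}(2n);\Q).
\end{equation}
Then there is an essential smooth family $\Phi:\prod_iS^{2k_i-1}\to\cE$ that passes through $\varphi^0$ and is null-homotopic in $\cE_t$ for every $t<1$.
\end{theorem}

Since $\op{Sp}(2n)\simeq U(n)$, the hypothesis (\ref{eq:H}) is automatic when $k=1$ or $2k>n^2$.

Here is the plan. A wall has zero area in $X(\varphi^0)$, so it is represented by an isotropic sphere. Near this sphere we deform $\omega$ over a disk of dimension $2k$. The deformed form is degenerate only at the center of the disk, and only along the sphere. Shrinking the ellipsoid slightly removes the degeneracy and makes the sphere a holomorphic curve, the only one of its class in the family. The boundary of the disk gives a sphere of embeddings of the full ellipsoid. If that sphere bounded in $\cE$, we would get a closed family with a nonzero curve count. This is impossible, because every closed family can be shrunk to a linear one.

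\subsection{The local model}\label{sec:model}

Let $\Sigma=\mathbb{CP}^1$, with complex structure $j$ and round area form $\sigma$ of total area $1$. Fix $k\ge1$, and put
\[
\cN=\bigoplus_{i=1}^{n-1}\mathcal O(-\ell_i),\qquad(\ell_1,\dots,\ell_{n-1})=(2,k,1,\dots,1).
\]
Give the summands their $SU(2)$-invariant Hermitian metrics, conjugate linear in the first slot. Let $\nabla$ be the Chern connection, and set $\omega_\cN=\op{Im}\langle\cdot,\cdot\rangle$. On the total space, $v$ denotes the fiber coordinate, $\nabla v$ the vertical projection, and $\xi_\Sigma$ the image in $T\Sigma$ of a tangent vector $\xi$. We identify $\Sigma$ with the zero section and omit pullbacks from the notation.

Let $\cH\cong H^1(\Sigma;\cN)$ be the space of harmonic $\cN$-valued $(0,1)$-forms. Its complex dimension is $\sum_i(\ell_i-1)=k$, and every $q\in\cH$ satisfies $d_\nabla q=0$. Define $|q|^2$ by $|q\xi|^2=|q|^2\sigma(\xi,j\xi)$, and put $\|q\|^2=\int|q|^2\sigma$. Let $\gamma_q$ be the coexact $1$-form on $\Sigma$ with $d\gamma_q=(\|q\|^2-|q|^2)\sigma$. Set
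\[
\lambda_q=\omega_\cN\big(v,\tfrac12\nabla v+q\big)+\gamma_q,\qquad\Theta_q=\nabla v+q,\qquad Q(v)=\pi\sum_i\ell_i|v_i|^2.
\]
Let $J_q$ be the almost complex structure that is standard on the fibers and lifts $j$ to $\ker\Theta_q$.

\begin{lemma}\label{lem:model}
\begin{itemize}
\item[(a)] We have
\[
d\lambda_q(\xi,\xi')=\omega_\cN(\Theta_q\xi,\Theta_q\xi')+\big(Q(v)+\|q\|^2\big)\,\sigma(\xi_\Sigma,\xi'_\Sigma).
\]
Thus $d\lambda_q(\xi,J_q\xi)>0$ for $\xi\ne0$, except when $q=0$ and $\xi\in T\Sigma$.
\item[(b)] As $q$ ranges over $\cH$, there is exactly one stable $J_q$-holomorphic map of genus zero in class $[\Sigma]$, namely the zero section for $q=0$. It is parametrically regular.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The curvature of the $i$th summand is $2\pi\sqrt{-1}\,\ell_i\sigma$. So the differential of $\frac12\omega_\cN(v,\nabla v)$ is
\[
(\xi,\xi')\mapsto\omega_\cN(\nabla_\xi v,\nabla_{\xi'}v)+Q(v)\sigma(\xi_\Sigma,\xi'_\Sigma).
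\]
Since $d_\nabla q=0$, the differential of $\omega_\cN(v,q)$ is $\omega_\cN(\nabla_\xi v,q\xi')+\omega_\cN(q\xi,\nabla_{\xi'}v)$. Since $q$ is antilinear, $\omega_\cN(q\xi,q\xi')=-|q|^2\sigma(\xi_\Sigma,\xi'_\Sigma)$. Complete the square and add $d\gamma_q$.

(b) The projection to $\Sigma$ is holomorphic, and its fibers contain no nonconstant closed curves. So a stable map in class $[\Sigma]$ is a single section $u$, and the Cauchy--Riemann equation reads $\bar\partial u+q=0$. As $q$ is harmonic and $H^0(\Sigma;\cN)=0$, this forces $q=0$ and $u=0$. The normal part of the linearized operator is $(u,q)\mapsto\bar\partial u+q$, which is an isomorphism $\Gamma(\cN)\oplus\cH\to\Omega^{0,1}(\cN)$. The tangential part is onto, with kernel the infinitesimal reparametrizations.
\end{proof}

Let $\D=\{\|q\|\le r\}\subset\cH$, and choose $q^0\in\partial\D$ with values in $\mathcal O(-2)$. The line $H^1(\mathcal O(-2))$ is $SU(2)$-invariant, so $|q^0|\equiv r$ and $\gamma_{q^0}=0$. Thus $\lambda_{q^0}$ vanishes along the zero section, and $\Sigma$ is isotropic for the symplectic form $d\lambda_{q^0}$.

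Put $K=\{|v|\le3\}$. Fix a cutoff $\chi(|v|)$ equal to $1$ for $|v|\le1$ and to $0$ for $|v|\ge2$, and set
\[
\nu_q=\chi\cdot(\lambda_q-\lambda_{q^0}).
\]
This $1$-form vanishes on vertical vectors. As $r\to0$, the forms $d\lambda_{q^0}+d\nu_q$ converge uniformly on $\{1\le|v|\le3\}$ to $d\lambda_0$, which is symplectic there. We fix $r$ so small that they are symplectic on this region for all $q\in\D$.

The next lemma lets us fit all of $K$ into a thin neighborhood of $\Sigma$ while preserving finitely many fibers. These fibers will be matched with the divisors.

\begin{lemma}[Contraction]\label{lem:contract}
Let $F\subset\cN$ be a finite union of fibers, and let $U$ be a neighborhood of $\Sigma$. There is an embedding $\psi:K\to U$, homotopic to the inclusion in $\cN$, with $\psi^{-1}(F)=F\cap K$ and $\psi^*d\lambda_{q^0}=\kappa\,d\lambda_{q^0}$ for some constant $\kappa>0$.
\end{lemma}

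\begin{proof}
Write $q=q^0$ and $\Theta=\Theta_q$. Given $\epsilon>0$, there are a section $u$ of $\cN$ and a function $f:\Sigma\to[0,1]$ such that
\[
u=O(\epsilon),\qquad\nabla u=-\tfrac12fq+O(\epsilon),
\]
and such that $u=0$ and $\nabla u=-\frac12q$ at each point of $F\cap\Sigma$. Indeed, near such a point choose a holomorphic coordinate $\zeta$ and a trivialization, and write $q=g(\zeta)\,d\bar\zeta$. Take $u=-\frac12f(|\zeta|)g(0)\bar\zeta$, where $f$ is a logarithmic cutoff equal to $1$ near $0$, supported in $\{|\zeta|<\epsilon\}$, and with $|\zeta f'|\le\epsilon$.

Consider the primitive
\[
\lambda_q+d\,\omega_\cN(v,u)=\omega_\cN\big(\tfrac12v-u,\Theta\big)+\omega_\cN\big(v,\tfrac12q+\nabla u\big)+\omega_\cN(u,q).
\]
By Lemma \ref{lem:model}(a), its Liouville vector field $Z$ satisfies
\[
\Theta Z=\tfrac12v-u,\qquad(Q+r^2)\,\sigma(Z_\Sigma,\cdot)=\omega_\cN\big(v,\tfrac12q+\nabla u\big)+\omega_\cN(u,q).
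\]
Along $F$ we get $Z_\Sigma=0$, so $Z$ is tangent to $F$. On $K$ we have $Z_\Sigma=\xi+O(\epsilon)$, where
\[
(Q+r^2)\,\sigma(\xi,\cdot)=\tfrac12(1-f)\,\omega_\cN(v,q\,\cdot).
\]
Evaluate this on $j\xi$ and use $\omega_\cN(v,qj\xi)=-\op{Re}\langle v,q\xi\rangle$. We find that $\op{Re}\langle v,q\xi\rangle\le0$; where $f=1$, this holds because $\xi=0$. Therefore, on $K$,
\[
Z(|v|^2)=2\op{Re}\big\langle v,\tfrac12v-u-qZ_\Sigma\big\rangle\ge|v|^2-O(\epsilon).
\]
Choose $r_1>0$ with $\{|v|\le r_1\}\subset U$. For small $\epsilon$ the right side is positive on $\{r_1/2\le|v|\le3\}$. So the backward flow of $Z$ preserves $K$ and eventually carries it into $U$. Take $\psi$ to be this flow at a large time.
\end{proof}

\subsection{Families of embeddings}\label{sec:families}

Fix $\varphi^0$ and $A_1,\dots,A_N$ as in Theorem \ref{thm:wall}. Extend $\varphi^0$ to a neighborhood of $E$, and put $X=X(\varphi^0)$. Let $K_i,\Sigma_i,\D_i,q_i^0$ be the model data for $k=k_i$.

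\begin{lemma}[Inserting the models]\label{lem:insert}
There are disjoint embeddings of $K_1,\dots,K_N$ into the smooth locus of $X$ with the following properties.
\begin{itemize}
\item[(a)] The pullback of $\omega$ to $K_i$ is $\kappa_i\,d\lambda_{q_i^0}$ for a constant $\kappa_i>0$.
\item[(b)] The preimage of $D$ in $K_i$ is a finite union of fibers, each meeting only one of the divisors.
\item[(c)] The sphere $\Sigma_i$ represents $A_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider one wall $A=(m;d_1,\dots,d_s)$, and drop the index $i$. Mark $m+\sum d_j$ points on $\Sigma$, and let $F$ be the union of the fibers over them. It is a symplectic hypersurface for $d\lambda_{q^0}$. By the Darboux theorem for a symplectic hypersurface, neighborhoods in $\cN$ of the marked points embed symplectically and disjointly into the smooth locus of $X$, with $F$ as the preimage of $D$. We send $m$ of the points to $D_0$ and $d_j$ of them to $D_j$. This gives small isotropic disks meeting $D$ positively and transversely.

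Since $X\setminus D$ is simply connected, these disks extend to a map $\Sigma\to X$ with no further intersections with $D$. It represents $A$, so it has area zero by (\ref{eq:class}). Apply Review \ref{rev:h} in $X\setminus D$ to the complement of the disks. We get an isotropic sphere with the same germ at the marked points. After small local Hamiltonian perturbations, the spheres for the $N$ walls are embedded and disjoint, since $2n>4$.

We have $c_1(T\cN|_\Sigma)=2-\sum\ell_i=-k-(n-3)=c_1(A)$. So the symplectic normal bundles of the isotropic sphere in $\cN$ and in $X$ are isomorphic. The isomorphism can be chosen to extend the given ones near the marked points, because the symplectic group is connected. The isotropic neighborhood theorem, proved by Moser's argument as in \cite[Ch.~3]{MS}, now gives a symplectic embedding of a neighborhood $U$ of $\Sigma\subset\cN$ that agrees with the local ones near the marked points. If $U$ is thin, the preimage of $D$ is $F\cap U$, and the images for different walls are disjoint. Compose with the map of Lemma \ref{lem:contract}.
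\end{proof}

From now on we regard the $K_i$ as subsets of $X$. For $q\in\D:=\prod_i\D_i$, define
\[
\omega_q=\omega+\sum_i\kappa_i\,d\nu_{q_i}.
\]
This closed form is symplectic except along the spheres $\Sigma_i$ with $q_i=0$, and $\omega_{q^0}=\omega$. Choose a smooth family of almost complex structures $J_q$ on $X$ that equals $J_{q_i}$ on $\{|v|\le\frac12\}\subset K_i$ and is tamed by $\omega_q$ elsewhere.

Next we shrink the ellipsoid. Use $\varphi^0$ as a coordinate chart, and let $\rho(H)$ be a cutoff equal to $1$ near $H=\alpha$ and supported in this chart. For small $\delta\ge0$, put
\[
t(\delta)=1-\delta/\alpha,\qquad\Lambda_\delta(z)=\big(1-\delta\rho(H)/H\big)^{1/2}z,\qquad\eta=-d\big(\rho(H)\lambda_{\rm std}/H\big).
\]
The map $\Lambda_\delta$ takes $\{H\ge\alpha\}$ to $\{H\ge\alpha-\delta\}$ and satisfies $\Lambda_\delta^*\omega=\omega+\delta\eta$. It therefore identifies $(X,\omega+\delta\eta)$ with $X(\varphi^0|_{t(\delta)E})$.

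By (\ref{eq:class}), the integral of $\eta$ over $\Sigma_i$ is the first entry $m_i>0$ of $A_i$. Choose $1$-forms $\vartheta_i$ on $\Sigma_i$ with $\eta|_{\Sigma_i}+d\vartheta_i=m_i\sigma$, and set
\[
\eta'=\eta+\sum_id(\chi\vartheta_i),\qquad\omega_{q,\delta}=\omega_q+\delta\eta'.
\]
The function $\omega_q(\xi,J_q\xi)$ is nonnegative on the compact set of pairs $(q,\xi)$ with $\xi$ a unit vector. It vanishes only when $\xi\in T\Sigma_i$ and $q_i=0$ for some $i$, and there $\eta'(\xi,J_q\xi)>0$. Hence there is $\delta_0>0$ such that $\omega_{q,\delta}$ tames $J_q$ for all $(q,\delta)$ in
\[
Y=\{(q,\delta)\in\D\times[0,\delta_0]\ :\ \delta>0,\text{ or }q_i\ne0\text{ for all }i\}.
\]

\begin{proposition}\label{prop:family}
There is a smooth family $\varphi_{q,\delta}\in\cE_{t(\delta)}$, for $(q,\delta)\in Y$, with $\varphi_{q^0,0}=\varphi^0$. It comes with a smooth family of symplectomorphisms $(X,\omega_{q,\delta})\to X(\varphi_{q,\delta})$ that preserve the divisors and respect the toric charts near the singular locus.
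\end{proposition}

\begin{proof}
Write $y=(q,\delta)$. The forms $\omega_y$ and $\omega+\delta\eta$ agree outside $\bigcup K_i$. They also have the same restriction to $D$, because $\nu_{q_i}$ and $\chi\vartheta_i$ vanish on the fibers of $K_i$. Lemma \ref{lem:straighten} gives diffeomorphisms $f_y$ with $f_y^*\omega_y=\omega+\delta\eta$ near $D$, and with $f_{q^0,0}=\op{id}$.

Push $f_y^*\omega_y$ forward by $\Lambda_\delta$ to $\op{int}(V)\setminus\varphi^0(t(\delta)E)$. The result equals $\omega$ near $\partial V$ and near the ellipsoid. Extending it by $\omega$, we get a smooth family of symplectic forms $\Omega_y$ on $V$. Each equals $\omega$ near $\partial V\cup\varphi^0(t(\delta)E)$, and $\Omega_{q^0,0}=\omega$.

The set $Y$ is star-shaped about $y_*=(q^0,\delta_0)$, and $H^2_c(\op{int}V;\R)=0$. Moser's argument along segments from $y_*$ gives diffeomorphisms $g_y$, compactly supported in $\op{int}(V)$, with $g_y^*\Omega_{y_*}=\Omega_y$. Then $G_y=g_{q^0,0}^{-1}\circ g_y$ satisfies $G_y^*\omega=\Omega_y$ and $G_{q^0,0}=\op{id}$. Put
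\[
\varphi_y=G_y\circ\varphi^0,
\]
which is symplectic on a neighborhood of $t(\delta)E$. The required symplectomorphisms are $G_y\circ\Lambda_\delta\circ f_y^{-1}$.
\end{proof}

We define
\[
\Phi:\prod_i\partial\D_i\to\cE,\qquad\Phi(q)=\varphi_{q,0}.
\]
This family passes through $\varphi^0$. Given $t<1$, choose $\delta\in(0,\delta_0]$ with $t(\delta)\ge t$. In $\cE_t$, the map $\Phi$ is homotopic to $q\mapsto\varphi_{q,\delta}$, which extends over $\D$. So $\Phi$ is null-homotopic in $\cE_t$.

\subsection{The curve count}

It remains to show that $\Phi$ is essential. We view $\D_i$ as the slice of $\D$ on which $q_l=q_l^0$ for all $l\ne i$, and we write $\Phi_i=\Phi|_{\partial\D_i}$.

\begin{proposition}\label{prop:independent}
The classes $[\Phi_i]\in H_{2k_i-1}(\cE;\Q)$ are linearly independent.
\end{proposition}

\begin{proof}
Fix $k$, let $I=\{i:k_i=k\}$, and suppose that $\sum_{i\in I}n_i[\Phi_i]=0$ with integers $n_i$. We show that all $n_i$ vanish. Along the way we may multiply the relation by a positive integer. We use Serre's theorem that stably framed bordism and homology agree after tensoring with $\Q$.

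\medskip\noindent\emph{Step 1: a closed family.} After multiplying the relation, there are a compact stably framed manifold $P_1$ and a map $\psi:P_1\to\cE$ with the following boundary. It consists of $|n_i|$ copies of $(\partial\D_i,\Phi_i)$, oriented according to the sign of $n_i$ and framed as the boundary of a disk. By Lemma \ref{lem:smooth}, we may take $\psi$ to be a smooth family that is constant in the collar direction near $\partial P_1$. Let $P$ be the closed stably framed $2k$-manifold obtained by capping $P_1$ with copies of the disks $\D_i$.

For $\delta\in(0,\delta_0]$, define $\Psi^\delta:P\to\cE_{t(\delta)}$ as follows. On each disk use $\varphi_{q,\delta}$. Along the collar of $\partial P_1$ use the restrictions of $\varphi_{q,\delta'}$, with $\delta'$ decreasing from $\delta$ to $0$. On the rest of $P_1$ use the restriction of $\psi$. We parametrize these families to be constant in the normal direction near the seams, so that $\Psi^\delta$ is smooth. Over $P_1$ it extends smoothly to $\delta=0$.

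The derivative at the origin gives a map $P\to\op{Sp}(2n)$, whose homotopy class does not depend on $\delta$. By (\ref{eq:H}), after a further multiplication we may add closed stably framed components to $(P_1,\psi)$ so that this map is rationally null-homologous. After multiplying once more, it extends to a smooth map $W\to\op{Sp}(2n)$, where $W$ is a compact oriented manifold with $\partial W=P$.

\medskip\noindent\emph{Step 2: curves of small area.} Over the disks, identify the cuts with $(X,\omega_{q,\delta})$ by Proposition \ref{prop:family}, and use the almost complex structures $J_q$. Extend these to a tame family on the cuts over the compact set $P_1\times[0,\delta_0]$.

In each cut choose a small open neighborhood $S$ of the singular locus, using the toric charts. We take $S$ to be the disjoint union of a part missing $D_1\cup\dots\cup D_s$ and a part missing $D_0$. Over the disks we also take it disjoint from the $K_i$. Let $U_i=\{|v|<\frac12\}\subset K_i$.

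For $(q,\delta)\in\D_i\times[0,\delta_0]$, the form $\omega_{q,\delta}$ tames $J_q$ away from $\Sigma_i$, even when $\delta=0$. By compactness and the monotonicity lemma, there is $\hbar>0$, independent of $\delta$, with the following property. A nonconstant closed holomorphic curve of area less than $\hbar$ lies in $S$ if it is over $P_1$, and lies in $S\cup U_i$ if it is over a copy of $\D_i$. The proof only uses small balls centered outside these sets. So the property persists after any resolution, and any tame choice of almost complex structure, that changes nothing outside a smaller neighborhood of the singular locus.

Fix $\delta>0$ with $m_i\delta<\hbar$ for all $i$. Let $\mathfrak X\to P$ be the symplectic fiber bundle with fibers $\widehat X(\Psi^\delta_p)$. We choose the resolution small enough for the previous paragraph, and for the compact families in Step 4.

\medskip\noindent\emph{Step 3: the count is $\pm n_i$.} Let $i\in I$. By (\ref{eq:class}), the invariant $\GW_{A_i}(\mathfrak X)$ is defined, and $A_i$ has area $m_i\delta<\hbar$. A stable map in this class is connected and has positive intersection number both with $D_0$ and with some $D_j$, $j\ge1$. So it cannot lie in the resolution of $S$. It therefore lies over a copy of some $\D_l$ with $l\in I$, and inside $U_l$.

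Then $A_i=eA_l$ for an integer $e$. Since $c_1(A_i)=c_1(A_l)\ne0$, we get $e=1$ and $l=i$. By Lemma \ref{lem:model}(b), there is exactly one such curve over each copy of $\D_i$, and it is embedded and regular. All these copies have the same orientation. So (GW1) gives
\[
\GW_{A_i}(\mathfrak X)=\pm n_i.
\]

\noindent\emph{Step 4: the count is zero.} Shrink $t$ to a small value $t'$, and apply Lemma \ref{lem:shrink}. This deforms $\Psi^\delta$ to the family of its linearizations at the origin. If $t'$ is small enough, the map $W\to\op{Sp}(2n)$ extends this to a family of linear embeddings $W\to\cE_{t'}$. The class $A_i$ extends by Lemma \ref{lem:class}. By (GW2) and (GW3), $\GW_{A_i}(\mathfrak X)=0$. Hence $n_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wall}]
By Proposition \ref{prop:independent}, there are classes $x_i\in H^{2k_i-1}(\cE;\Q)$ dual to the $[\Phi_i]$. Modulo decomposables, the classes $\Phi^*x_i$ are the standard generators of the exterior algebra $H^*(\prod_iS^{2k_i-1};\Q)$. So $\Phi^*$ is onto and $\Phi_*$ is injective. The remaining claims were proved in \S\ref{sec:families}.
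\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:tori} and Proposition \ref{prop:balls}}

We need two elementary observations.

\begin{lemma}[Approximation]\label{lem:approx}
Every $a\in(0,\infty)^n$ is a limit of rational vectors whose periods tend to infinity and whose weights have $|w|$ even.
\end{lemma}

\begin{proof}
Let $w_1$ be a large prime. For $i\ge2$, choose an integer $w_i$ within $2$ of $w_1a_1/a_i$. We can arrange that $w_1\nmid w_2$ and, by the choice of $w_3$, that $|w|$ is even. Choose a rational $\alpha$ within $1$ of $w_1a_1$. The vector $(\alpha/w_i)_i$ has period $\alpha$, and it tends to $a$ as $w_1\to\infty$.
\end{proof}

\begin{lemma}[Persistence]\label{lem:persist}
Let $V$ be $E(b)$ or $P(b)$, and let $\Phi$ be a family given by Theorem \ref{thm:wall}. Suppose that $(a',b')$ is close enough to $(a,b)$, with $a_i'>a_i$ and $b_i'<b_i$ for all $i$. Then $\Phi$ extends to an essential family of embeddings of $E(a')$ into $E(b')$, respectively $P(b')$. If $\varphi^0$ is the inclusion, the extended family can be taken to pass through the inclusion.
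\end{lemma}

\begin{proof}
By compactness, the maps $G_{q,0}\circ\varphi^0$ are symplectic on a fixed neighborhood of $E(a)$, and map it into a compact subset of $\op{int}(V)$. This gives the extension. It is essential because it restricts to the essential family $\Phi$. The last claim follows from $G_{q^0,0}=\op{id}$, if we extend $\varphi^0$ by the inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with (b). Let $\alpha=\op{per}(a)$ and $\beta=\op{per}(b)$. For a common positive integer multiple $T$ of $\alpha$ and $\beta$, the tuple $A=(T/\alpha;T/\beta)$ satisfies the first condition in (\ref{eq:wall}), and
\[
k(A)=T\Big(\sum_i\frac1{a_i}-\sum_i\frac1{b_i}-\frac1\alpha-\frac1\beta\Big)-(n-3).
\]
Under (\ref{eq:star}), this tends to infinity with $T$. Apply Theorem \ref{thm:wall} to $N$ such walls with $k\ge N$ and $2k>n^2$.

Next we prove density. Let $(a,b)\in\mathcal U$. By Lemma \ref{lem:smooth}, $E((1+\epsilon)a)$ still embeds into $E(b)$ for small $\epsilon>0$; the same lemma shows that $\mathcal U$ is open. The $l$th Gutt--Hutchings capacity of $E(a)$ is the $l$th smallest positive integer multiple of the $a_i$, counted with repetition, and it is monotone under symplectic embeddings of ellipsoids \cite{GH}. It is asymptotic to $l/\sum_ia_i^{-1}$. Hence $\sum_i1/a_i>\sum_i1/b_i$. Approximating both $a$ and $b$ as in Lemma \ref{lem:approx} gives rational pairs in $\mathcal U$ that satisfy (\ref{eq:star}).

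For (a), let $\mathcal O_N$ be the interior of the set of pairs admitting the required map for a given $N$. By (b) and Lemma \ref{lem:persist}, the closure of $\mathcal O_N$ contains a dense subset of $\mathcal U$. By Baire's theorem, $\bigcap_N\mathcal O_N$ is a dense $G_\delta$ subset of $\mathcal U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
For a polydisk we have $\beta_j=b_j$ and $|w^j|=1$. Suppose that there are infinitely many walls with $k=1$. Then Theorem \ref{thm:wall}, with $\varphi^0$ the inclusion, gives essential tori of every dimension in its component. The first rational homology of that component is then infinite-dimensional, so its fundamental group is not finitely generated. By Lemma \ref{lem:persist} and Baire's theorem, it suffices to find a dense set of pairs in $\mathcal V$ with infinitely many such walls.

Label the factors so that $b_1$ is smallest and $b_n$ is largest. We have $(|w|-1)/\alpha=\sum_i1/a_i-1/\alpha$. By Lemma \ref{lem:approx}, after a small perturbation we may assume that $a$ and $b$ are rational, that $|w|$ is even, and that
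\begin{equation}\label{eq:straddle}
b_1<\frac{2\alpha}{|w|-1}<b_n.
\end{equation}
Take a large $m\equiv n\pmod2$, and let $e$ be the integer $\frac12\big(m(|w|-1)-n+2\big)$. By (\ref{eq:straddle}), we have $eb_1<m\alpha<eb_n$. So there are integers $d_1,d_n\ge0$ with
\[
d_1+d_n=e,\qquad|d_1b_1+d_nb_n-m\alpha|\le b_n.
\]
Rescale $b$ by the rational factor $m\alpha/(d_1b_1+d_nb_n)=1+O(1/m)$. Then (\ref{eq:straddle}) still holds, and $(m;d_1,0,\dots,0,d_n)$ is a wall with $k=1$.

Again by (\ref{eq:straddle}), the homogeneous equations
\[
m'\alpha=d_1'b_1+d_n'b_n,\qquad m'(|w|-1)=2(d_1'+d_n')
\]
have a solution in positive integers. Adding its multiples gives infinitely many walls with $k=1$.

For $a=(1,2,2)$ and $b=(\frac54,3,3)$ we have $\alpha=2$ and $w=(2,1,1)$. The tuples $(14l-5;\,20l-8,0,l)$ with $l\ge1$ are walls with $k=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:balls}]
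Here $\alpha=c$, $\beta_1=1$ and $w=w^1=(1,\dots,1)$. The walls are the pairs $(m;d)$ with $d/m=c$ for which the integer $k$ in the statement is positive. There are infinitely many, since $k=m\big(n-1-(n+1)c\big)-(n-3)$ and $c<\frac{n-1}{n+1}$. Unitary maps give a family $U(n)\to\cE$ whose derivative at the origin is a homotopy equivalence to $\op{Sp}(2n)$. So (\ref{eq:H}) holds in every degree, and Theorem \ref{thm:wall} applies.
\end{proof}

\section{Spaces of symplectic embeddings}\label{sec:technical}

We close with the three technical facts used above. They are versions with parameters of standard arguments; compare \cite[Ch.~3]{MS} and \cite[\S4]{CM}.

\begin{lemma}[Extension and smoothing]\label{lem:smooth}
Every symplectic embedding $E(a)\to\op{int}(V)$ extends symplectically to a neighborhood of $E(a)$. Let $P$ be a compact manifold, and let $P\to\cE$ be a continuous map that is a smooth family near $\partial P$. Then it is homotopic to a smooth family, relative to a neighborhood of $\partial P$.
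\end{lemma}

\begin{proof}
Apply a continuous linear extension operator $C^\infty(E,\C^n)\to C^\infty(\C^n,\C^n)$, and patch the result with the given extensions near $\partial P$ by a partition of unity on $P$. We get a continuous family of maps $\psi_p$ that embed a fixed neighborhood of $E$ into $\op{int}(V)$. The form $\psi_p^*\omega-\omega$ vanishes on $E$, and hence to infinite order along $\partial E$. So does its primitive given by the radial homotopy formula. Moser's argument with this primitive makes $\psi_p$ symplectic on a smaller neighborhood of $E$. It changes nothing on $E$, and changes nothing at all near $\partial P$. This proves the first claim.

For the second, approximate $p\mapsto\psi_p$ by a map that is smooth in $p$ and unchanged near $\partial P$. If the approximation is close enough, the same Moser correction applies to it, and to the straight-line homotopy between the two.
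\end{proof}

\begin{lemma}[Shrinking]\label{lem:shrink}
Let $\varphi_p$ be a compact smooth family in $\cE_t$. For all sufficiently small $t'$, its restriction to $t'E$ is smoothly homotopic in $\cE_{t'}$ to the family of linear maps $d\varphi_p(0)$.
\end{lemma}

\begin{proof}
Use the Alexander trick
\[
\varphi_p^\tau(z)=\tau\varphi_p(0)+\tau^{-1}\big(\varphi_p(\tau z)-\varphi_p(0)\big),\qquad\tau\in(0,1].
\]
These maps are symplectic embeddings, and they extend smoothly to $\tau=0$ by $d\varphi_p(0)$. Since $V$ is convex and contains the origin in its interior, the points $\tau\varphi_p(0)$ stay in a compact subset of $\op{int}(V)$. So the images of $t'E$ lie in $\op{int}(V)$ when $t'$ is small.
\end{proof}

\begin{lemma}[Straightening]\label{lem:straighten}
Let $\omega_y$ and $\omega_y'$ be smooth families of symplectic forms on $X$ with the same symplectic restriction to $D$. Suppose that they agree outside a compact set $C$ that misses the singular locus and the intersections of the $D_j$. Then there is a smooth family of diffeomorphisms $f_y$ of $X$, equal to the identity on $D$ and outside a small neighborhood of $C$, such that $f_y^*\omega_y=\omega_y'$ near $D$. Moreover, $f_y=\op{id}$ whenever $\omega_y=\omega_y'$.
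\end{lemma}

\begin{proof}
We work near $C\cap D$, where $D$ is a smooth hypersurface. The two forms induce the same orientation on $X$ and on $D$, hence on the rank two bundle $TX/TD$. So there is a unique automorphism $L_y$ of $TX|_D$ with three properties: it is the identity on $TD$, it acts by a positive scalar on $TX/TD$, and $L_y^*\omega_y=\omega_y'$. It carries the $\omega_y'$-complement of $TD$ to the $\omega_y$-complement, and it is the identity outside $C$.

The eigenvalues of $L_y$ are positive, so $\log L_y$ is defined, smooth, and zero on $TD$. Using a fixed tubular neighborhood and cutoff, choose a vector field that vanishes on $D$ and has linearization $\log L_y$. Its time one flow $h_y$ satisfies $h_y^*\omega_y=\omega_y'$ on $TX|_D$.

The homotopy formula in the tubular neighborhood gives a primitive of $h_y^*\omega_y-\omega_y'$ that vanishes along $D$. Near $D$, it also vanishes away from a small neighborhood of $C$. Moser's argument with this primitive corrects $h_y$ to the required map near $D$. Cut off the Moser vector field outside a thin tube, whose width may depend smoothly on $y$. All the vector fields used vanish when $\omega_y=\omega_y'$.
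\end{proof}

\end{document}
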